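\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hmargin=2.2cm,vmargin=2.5cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{note}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Efimov Effect for Four or More Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N\geq4$ spinless particles in dimension three with bounded, short-range pair interactions, assuming that no subsystem has negative spectrum. Amado and Greenwood argued in 1973 that, in contrast with the case $N=3$, there can be only finitely many bound states. The existing proofs need additional restrictions on the zero-energy states of the subsystems.

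We show that for $N=4$ the statement holds without such restrictions and for all masses. In particular, resonant pairs do not produce a four-body Efimov effect.

For every $N\geq5$ we show that the statement is false, even for identical bosons. We construct a smooth, compactly supported pair potential, radial if $N=5$, such that no subsystem has negative spectrum while the number of eigenvalues below $z<0$ grows at least like $|\log|z||$ as $z\to0$. One step of the proofs uses the description of contact interactions by Dirichlet forms whose weight is a sum of singular functions.

\medskip\noindent\emph{MSC 2020: 81Q10; 81V70; 35P15.}
\end{abstract}
\maketitle

\section{Introduction}

Three quantum particles in $\R^3$ can have infinitely many bound states even if the forces have finite range and no two of the particles bind. This is the \emph{Efimov effect} (\cite{E}), which occurs when at least two pairs have a zero-energy resonance. It was proved by Yafaev (\cite{Y}, see also \cite{OS}), and the number of eigenvalues below $z<0$ is known to grow like $|\log|z||$ (\cite{S}, \cite{T}).

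For $N\geq4$ one has to distinguish two situations. If the essential spectrum starts at a negative threshold, given by three bound clusters, the clusters may reproduce the three-body effect (\cite{W}). Here we are concerned with the other situation, where \emph{no subsystem has negative spectrum}. Amado and Greenwood (\cite{AG}) claimed that in this case there is no Efimov effect for four or more particles. Roughly speaking, the reason is that a zero-energy state of three or more particles should be square integrable, and then it cannot mediate a long-range force.

The claim has been proved under additional hypotheses. Gridnev (\cite{G2}) assumes that no pair is resonant and that no subsystem of at most $N-2$ particles has a zero eigenvalue. This covers four identical bosons. Barth, Bitter and Vugalter (\cite{BBV}), developing the method of \cite{VZ}, exclude virtual levels in all subsystems of at most $N-2$ particles. In other settings the effect does occur: it has been found numerically for three fermions and a different particle (\cite{CMP}), and proved for four particles in the plane with three-body forces (\cite{RS}).

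Two cases of the original problem are left open by these results. The first is $N=4$ with resonant pairs. A triple containing such a pair can have a zero-energy state which is not square integrable (see \cite{G3}), and a conjecture on the existence of a ``true'' four-body effect was put forward in \cite{G2}. On the other hand, a formal analysis for one resonant pair (\cite{Ni}) suggests finiteness. The second case is $N\geq5$ with zero-energy states in subsystems of different sizes. We prove that in the first case the discrete spectrum is always finite, and that in the second it can be infinite.

In Lemma~\ref{neg} we use an idea from the work of Ferretti and Teta on contact interactions (\cite{FT}), which builds on the Dirichlet forms of \cite{AHS}. One takes as a weight a sum of singular functions, one for each coincidence hyperplane. Near a given hyperplane, the remaining terms of the sum contribute to the regular part of the boundary condition. As a consequence, the Dirichlet form of the weight describes a contact interaction together with a repulsion of Coulomb type acting on the charges. In \cite{FT} this repulsion stabilizes the gas. We read the identity in the opposite direction: if the repulsion is absent, the weight yields trial functions with negative energy.

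For $N$ bosons, we tune the potential so that both $N-2$ and $N-1$ particles are at the threshold of binding. We then show that the zero-energy solution for $N-1$ particles is itself a sum of singular functions of this kind, with a whole cluster in place of one member of the pair. For $N=4$, the Dirichlet form of a resonant pair shows instead that its relative coordinate counts as a single dimension. A triple containing the pair thus behaves like a particle in dimension four, and this is just enough to exclude the effect.

\medskip
We use the following notation.

\noindent - All functions are real, $\jb{x}=(1+|x|^2)^{1/2}$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ refer to $L^2$.

\noindent - $A[\psi]$ is the quadratic form of $A$, and ``$A\geq B$ on $\Omega$'' refers to $H^1$ functions supported in $\Omega$.

\noindent - $\zeta:[0,\infty)\to[0,1]$ is a smooth function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

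\noindent - $c,C$ are positive constants which may change from line to line.

\section{Formulation of the Main Results}

Let the particles have masses $m_1,\dots,m_N>0$ and real pair potentials satisfying
\begin{equation}\label{decay}
|V_{ij}(x)|\leq C\jb{x}^{-2-\beta},\qquad\text{for some }\beta>0.
\end{equation}
For a cluster $\cC\subseteq\{1,\dots,N\}$, let $X_\cC$ be the space of its configurations with centre of mass at the origin, with the Euclidean norm $(\sum_{i\in\cC}2m_i|x_i|^2)^{1/2}$. We define
\[
h_\cC:=-\Delta+\sum_{i<j,\ i,j\in\cC}V_{ij}(x_i-x_j)\qquad\text{in }L^2(X_\cC),
\]
and we write $\cH$ for the Hamiltonian of all the particles. If $\cC\subset\cS$, we denote by $q_\cC$ the orthogonal projection of $x\in X_\cS$ on $X_\cC$. Its norm is comparable with the diameter of the cluster. If $\cS\setminus\cC$ is a single particle, we use orthogonal coordinates $x=(q_\cC,\xi_\cC)$ with $\xi_\cC\in\R^3$. By the HVZ theorem, $\sigma_{\rm ess}(\cH)=[0,\infty)$ if and only if $h_\cC\geq0$ for all proper clusters.

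A cluster, or its Hamiltonian, is called \emph{subcritical} if $h_\cC\geq-c\Delta$ for some $c>0$. It is called \emph{critical} if $h_\cC\geq0$ but $h_\cC\geq\eps\jb{q_\cC}^{-2}$ fails for every $\eps>0$. A critical pair is called \emph{resonant}. A pair with $h_\cC\geq 0$ is either resonant or subcritical (see Lemma~\ref{dich}). Finally, the Hardy constant at infinity of a Schr\"odinger operator $h$ is
\[
\Lambda(h):=\sup\big\{t\in\R\ \big|\ h\geq t|x|^{-2}\text{ outside some ball}\big\}.
\]

The following proposition is the basic estimate for both theorems.

\begin{prop}\label{ext}
Let $\cS$ be a cluster of $k\geq3$ particles. Assume that $h_\cC\geq0$ for all $\cC\subsetneq\cS$ and that the resonant pairs in $\cS$ are mutually disjoint.
\begin{enumerate}
\item[(i)] If all $\cC\subsetneq\cS$ are subcritical, then $\Lambda(h_\cS)\geq4$.
\item[(ii)] If $k=3$ and one pair is resonant, then $\Lambda(h_\cS)\geq1$.
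\item[(iii)] If $k=4$, or if $k\geq5$ and all $\cC\subset\cS$ with at most $k-2$ particles are subcritical, then $\Lambda(h_\cS)>0$.
\end{enumerate}
\end{prop}

The cases without resonant pairs are essentially known (\cite{G1}, \cite{G2}, \cite{BBV}). We include them because we need the form of the estimates.

\begin{theo}\label{four}
Let $N=4$, let the masses be arbitrary and assume \eqref{decay}. If $\sigma_{\rm ess}(\cH)=[0,\infty)$, then $\cH$ has finitely many negative eigenvalues.
\end{theo}

We now turn to $N\geq5$ identical bosons of mass $\frac12$, with an even, bounded and compactly supported pair potential $V$. We write $h_k$ and $X_k$ for clusters of $k$ particles, we set $n:=N-2\geq3$, and we consider the condition
\begin{equation}\label{A}
h_2,\dots,h_{n-1}\ \text{ are subcritical},\qquad h_n\ \text{ and }\ h_{n+1}\ \text{ are critical}.
\end{equation}
It implies $\sigma_{\rm ess}(\cH)=[0,\infty)$.

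\begin{prop}\label{res}
Assume \eqref{A}. There are positive, permutation symmetric solutions of $h_n\varphi=0$ and $h_{n+1}u=0$ such that $\|\varphi\|=1$ and
\begin{equation}\label{sum}
u-\sum_{|\cC|=n}\frac{\varphi(q_\cC)}{\jb{\xi_\cC}}\in L^2(X_{n+1}).
\end{equation}
\end{prop}

Given $\vartheta\in(0,\frac\pi2)$, let $s(\vartheta)$ be the positive solution of
\begin{equation}\label{seq}
\frac{s\cosh(\pi s/2)}{\sinh(\vartheta s)}=\frac{2}{\sin2\vartheta}.
\end{equation}
It exists and is unique, since the left-hand side increases from $1/\vartheta<2/\sin2\vartheta$ to infinity.

\begin{theo}\label{five}
Let $N\geq5$.
\begin{enumerate}
\item[(i)] There is an even $V\in C_c^\infty(\R^3)$ satisfying \eqref{A}. For $N=5$ it can be chosen radial.
\item[(ii)] Whenever \eqref{A} holds, the number $\mathcal N(z)$ of eigenvalues of $\cH$ below $z$ in the bosonic subspace satisfies
\[
\liminf_{z\to0^-}\frac{\mathcal N(z)}{|\log|z||}\geq\frac{s(\vartheta_N)}{2\pi}>0,\qquad\vartheta_N:=\arcsin\frac1{N-1}.
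\]
\end{enumerate}
\end{theo}

\begin{note}
The mechanism in Theorem~\ref{five} is a three-cluster effect in which one cluster has zero binding energy. By the result of \cite{G2}, a zero eigenvalue in some cluster of at most $N-2$ particles is unavoidable in any bosonic example. We do not prove a matching upper bound for $\mathcal N(z)$.
\end{note}

\begin{note}
The hypothesis of Theorem~\ref{four} concerns the operator without symmetry restrictions. For bosons this makes no difference, since the bottom of each cluster spectrum is unchanged by the symmetry. The theorem does not apply to the fermionic system of \cite{CMP}.
\end{note}

The rest of the paper is organized as follows.

\noindent Section~\ref{forms} contains three lemmas on quadratic forms.

\noindent Section~\ref{proofs} is devoted to Propositions~\ref{ext} and~\ref{res}, Theorem~\ref{four} and Theorem~\ref{five}(ii).

\noindent In Section~\ref{constr} we construct the potentials of Theorem~\ref{five}(i).

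\noindent Appendix~\ref{app} contains some standard facts about zero-energy solutions.

\section{The Quadratic Forms}\label{forms}

For $h=-\Delta+\cV$ and a Lipschitz function $g$, we shall often use the identity
\begin{equation}\label{gs}
h[gw]=\|w\nabla g\|^2+\langle g^2w,hw\rangle
\end{equation}
and its consequence, the IMS localization formula. If $hw=0$, the right-hand side is the Dirichlet form with weight $w$.

The first lemma shows that a cluster with $\Lambda\geq1$ hardly reacts to a distant attraction. It is essential that the borderline value $1$ is allowed.

\begin{lemma}\label{key}
Let $h=-\Delta+\cV\geq0$, with $\cV$ bounded and $\Lambda(h)\geq1$. Then
\[
h-\tfrac12|q|^{-2}\one_{\{|q|\geq R\}}\geq-o(R^{-2}),\qquad R\to\infty.
\]
\end{lemma}

\begin{proof}
Fix an integer $m\geq4$ and let $R$ be so large that $h\geq(1-\frac1m)|q|^{-2}$ on $\{|q|\geq2^{-m}R\}$. Suppose that the bottom $E$ of the spectrum of the perturbed operator is negative. The perturbation is relatively compact, so there is a normalized eigenfunction $\psi$. Since $h\geq0$,
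\[
-E\leq\tfrac12I,\qquad I:=\int_{|q|\geq R}|q|^{-2}\psi^2 .
\]
Let $a\in\{2^{-1}R,\dots,2^{-m}R\}$ and $g=(\min\{|q|,R\}-a)_+$. We apply the Hardy bound to $g\psi$ and use \eqref{gs}, obtaining
\[
\Big(\frac12-\frac1m\Big)(R-a)^2I\leq\int_{a<|q|<R}\Big[1-\Big(1-\frac1m\Big)\Big(1-\frac a{|q|}\Big)^2\Big]\psi^2\leq\frac1m+\int_{|q|>a}\frac{2a}{|q|}\,\psi^2 .
\]
The left-hand side is at least $R^2I/16$. We sum over the $m$ values of $a$. Those smaller than $|q|$ add up to at most $2|q|$, hence $mR^2I/16\leq5$. Therefore $-E\leq40/(mR^2)$.
\end{proof}

\begin{lemma}\label{pair}
Let $\sigma$ be a resonant pair and $K=h_\sigma-\Delta_y$ in $L^2(\R^3_x\times\R^3_y)$. Then $\Lambda(K)\geq1$.
\end{lemma}

\begin{proof}
Set $r=|x|$ and $\rho^2=r^2+|y|^2$. By Lemma~\ref{dich} there is $f>0$ with $h_\sigma f=0$ and $rf\to1$ at infinity. For $\psi=fg$ we have $K[\psi]=\int f^2|\nabla g|^2$. Given $\eps\in(0,1)$, choose $a$ such that $|r^2f^2-1|\leq\eps$ for $r\geq a$. Then
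\[
K[\psi]\geq(1-\eps)\int_{S^2}d\hat x\int_{r>a}\big(|\partial_rg|^2+|\nabla_yg|^2\big)\,dr\,dy .
\]
The inner integral is over a half-space of $\R^4$. After an even reflection, the Hardy inequality in $\R^4$ bounds it from below by $\int_{r>a} g^2\big((r-a)^2+|y|^2\big)^{-1}dr\,dy$. Thus
\[
K[\psi]\geq\frac{1-\eps}{1+\eps}\int_{r>a}\rho^{-2}\psi^2 .
\]
Since $f\notin L^2$, there is $b>a$ with $\int_{r<a}f^2\leq\eps\int_{r<b}f^2$. For fixed $y$, we subtract from $g$ its mean on $\{r<b\}$ with weight $f^2$ and use the Poincar\'e inequality. This gives
\[
\int_{r<a}\psi^2\,dx\leq2\eps\int\psi^2\,dx+C_b\int f^2|\nabla_xg|^2\,dx .
\]
Let $\psi$ be supported in $\{\rho\geq R\}$ with $R\geq 2a$. Then the left-hand side vanishes unless $|y|\geq R/2$. Dividing by $|y|^2$ and using the Hardy inequality in $y$, we get $\int_{r<a}\rho^{-2}\psi^2\leq(8\eps+4C_bR^{-2})K[\psi]$. It remains to let $R\to\infty$ and then $\eps\to0$.
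\end{proof}

Next, consider three particles with masses $m_0,m_1,m_2$ and configuration space $\R^6$. For $\sigma=1,2$, let $(x_\sigma,y_\sigma)$ be orthonormal Jacobi coordinates such that $\pi_\sigma=\{x_\sigma=0\}$ is the coincidence hyperplane of the particles $0$ and $\sigma$. Let $\pi_3$ be the third hyperplane and $\Pi=\pi_1\cup\pi_2\cup\pi_3$. We write $r_\sigma=|x_\sigma|=\rho\sin\theta_\sigma$ and $|y_\sigma|=\rho\cos\theta_\sigma$. On $\pi_1$ one has $\theta_2=\frac\pi2-\vartheta$, and vice versa, where
\[
\sin^2\vartheta=\frac{m_1m_2}{(m_0+m_1)(m_0+m_2)}.
\]
We take functions of the form
\begin{equation}\label{trial}
\psi=\psi_0+\sum_{\sigma=1,2}\frac{b_\sigma}{r_\sigma},\qquad b_\sigma=\zeta(r_\sigma/\delta)\,a(y_\sigma),
\end{equation}
with $\psi_0\in C_c^\infty(\R^6\setminus\Pi)$ and a radial charge $a\in C_c^\infty(\{|y|>1\})$. Here $\delta>0$ is any number so small that the supports of $b_1,b_2$ are disjoint and each meets only its own hyperplane. The energy of two contact interactions with infinite scattering length is
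\begin{equation}\label{Q}
\cQ[\psi]:=\|\nabla\psi_0\|^2+\sum_{\sigma=1,2}\Big(2\Big\langle-\Delta\psi_0,\frac{b_\sigma}{r_\sigma}\Big\rangle+\int\frac{|\nabla b_\sigma|^2}{r_\sigma^2}\Big).
\end{equation}

\begin{lemma}\label{neg}
Let $\ell>0$ and let $d<s(\vartheta)\ell/\pi$ be a positive integer. Then $\cQ$ is negative definite on a $d$-dimensional space of functions \eqref{trial}, with $\psi_0,b_1,b_2$ supported in $\{1<\rho<2e^\ell\}$. If $m_1=m_2$, the functions $\psi_0$ can be taken symmetric in the particles $1$ and $2$.
\end{lemma}

\begin{proof}
Let $\psi_1=\sum_\sigma b_\sigma/r_\sigma$. In the sense of distributions,
\[
-\Delta\psi_1=\kappa+4\pi\sum_\sigma a(y_\sigma)\,\delta_0(x_\sigma),\qquad\kappa:=-\sum_\sigma r_\sigma^{-1}(\partial_{r_\sigma}^2+\Delta_{y_\sigma})b_\sigma\in L^2 .
\]
Hence $\cQ[\psi]=\|\nabla\psi_0\|^2+2\langle\psi_0,\kappa\rangle+\langle\psi_1,\kappa\rangle$. This expression is continuous in $\psi_0\in H^1$, and $\Pi$ has zero capacity. It is therefore enough to find the required space with $\psi_0\in H^1$, compactly supported in the shell. If $\psi_0\in H^2$, the same distributional identity gives
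\begin{equation}\label{green}
\cQ[\psi]=\int_{\R^6\setminus\Pi}\psi\,(-\Delta\psi)-4\pi\sum_\sigma\langle a,\psi_0|_{\pi_\sigma}\rangle .
\end{equation}

Following \cite{FT}, we introduce a weight with one singular term for each hyperplane. For the angular profile we take the one found by Efimov (see also \cite{FFT}),
\[
\phi_s:=\sum_{\sigma=1,2}\frac{\sinh\big(s(\frac\pi2-\theta_\sigma)\big)}{\sinh(\frac{\pi s}2)\,|x_\sigma||y_\sigma|},\qquad s>0 .
\]
It is smooth outside $\pi_1\cup\pi_2$. Let $\psi=\phi_s\,g(\log\rho)$ with $g\in C_c^\infty(0,\ell)$. On functions of $r=|x|$ and $t=|y|$ the Laplacian is $(rt)^{-1}(\partial_r^2+\partial_t^2)\,rt$, so that $-\Delta\psi=\rho^{-2}\phi_s(-g''-s^2g)$ outside $\Pi$.

We decompose $\psi$ as in \eqref{trial}, with $a(y)=g(\log|y|)/|y|$. Near $\pi_\sigma$ the remainder $\psi_0$ is a smooth function plus $r_\sigma$ times a smooth function. In particular $\psi_0\in H^2$, and its trace is
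\[
\psi_0|_{\pi_\sigma}=\frac{\gamma(s)}{|y|}\,a(y),\qquad\gamma(s)=\frac{2\sinh(\vartheta s)}{\sin2\vartheta\,\sinh(\pi s/2)}-s\coth\frac{\pi s}2 .
\]
With $c_s=\int_{S^5}\phi_s^2$, equation \eqref{green} becomes
\[
\cQ[\psi]=c_s\int_0^\ell\big(g'^2-s^2g^2\big)\,dt-8\pi\gamma(s)\int_{\R^3}\frac{a(y)^2}{|y|}\,dy .
\]
Here $c_s\int g'^2$ is the Dirichlet form of $\phi_s$, and the last term is the three-body term of \cite{FT} with the opposite sign. One has $\gamma(0^+)>0$, and $\gamma(s)=0$ precisely for $s=s(\vartheta)$. For this value, the form in $g$ is negative definite on a $d$-dimensional subspace of $C_c^\infty(0,\ell)$. If $m_1=m_2$, then $\psi_0$ is symmetric and its approximants can be symmetrized.
\end{proof}

\section{Proof of the Main Results}\label{proofs}

\begin{proof}[Proof of Proposition~\ref{ext}]
We write $h=h_\cS$, $\rho=|x|$ and $w=\sum_\tau|q_\tau|^{-2}$, where $\tau$ runs over the non-resonant pairs. Every cluster $\cC$ of three or more particles contains such a pair, so $w\geq|q_\cC|^{-2}\geq\rho^{-2}$.

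Call a partition $\cA$ of $\cS$ \emph{admissible} if each block is a single particle, a subcritical cluster or a resonant pair. Let $h_\cA$ be obtained from $h$ by deleting the interactions between different blocks. It is the sum of the block Hamiltonians and of the kinetic energy of the relative motion of the blocks. Then
\begin{equation}\label{adm}
h_\cA\geq cw .
\end{equation}
Indeed, a non-resonant pair $\tau$ either lies in a subcritical block or joins two blocks. In the first case we use the Hardy inequality in $q_\tau$. In the second we use it in the relative position of the two centres of mass, with the internal coordinates fixed.

We localize with logarithmic cutoffs, as in \cite{VZ}, \cite{BBV}. Let $\Theta:\R\to[0,\frac\pi2]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $\frac\pi2$ on $[1,\infty)$. For large $L$, let $j_\cC$ and $\tilde\jmath_\cC$ be the sine and the cosine of
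\[
\Theta\big(L^{-1}\log(\rho/|q_\cC|)-m\big).
\]
We take $m=3$ for non-resonant pairs and, in case (iii), $m=1$ for clusters of $k-1$ particles. Then $|q_\cC|\leq e^{-mL}\rho$ on the support of $j_\cC$, and $|q_\cC|\geq e^{-(m+1)L}\rho$ on that of $\tilde\jmath_\cC$. The localization error is supported in the overlap and bounded by $CL^{-2}|q_\cC|^{-2}$. In what follows $\psi$ is supported in $\{\rho\geq R\}$, and $R$ is chosen after $L$.

\smallskip\noindent\emph{Step 1: pairs.} In case (iii) we assume for the moment that $\psi$ is also supported in
\[
\Omega:=\{|q_\cC|\geq e^{-2L}\rho\ \text{ for all }\cC\text{ with }|\cC|=k-1\}.
\]
We localize with respect to all non-resonant pairs. The pieces $\psi_G$ are labelled by the set $G$ of pairs $\tau$ which receive the factor $j_\tau$, and the total error is at most $CL^{-2}w$. For $\psi_G\neq0$, let $\cA$ be the partition into connected components of the graph formed by $G$ and by those resonant pairs which meet no pair of $G$.

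A component $\cC$ of $G$ satisfies $|q_\cC|\leq Ce^{-3L}\rho$ on the support of $\psi_G$. It is thus a proper cluster, and in case (iii) it has at most $k-2$ particles. If $k=3$, or $k=4$ in case (iii), it is a non-resonant pair. Hence $\cA$ is admissible in all cases.

Moreover, every pair $\sigma$ joining two blocks satisfies $|q_\sigma|\geq e^{-4L}\rho$ on the support of $\psi_G$. If $\sigma$ is not resonant, this holds because $\sigma\notin G$. If it is resonant, then $k\leq4$ and $\sigma$ meets some $\tau\in G$. The claim then follows from $|q_{\sigma\cup\tau}|\geq e^{-2L}\rho$ and $|q_\tau|\leq e^{-3L}\rho$. By \eqref{decay} and \eqref{adm} we obtain
\[
h[\psi]\geq\big(1-CL^{-2}-C_LR^{-\beta}\big)\sum_Gh_\cA[\psi_G].
\]
If $G\neq\emptyset$, then $cw\geq ce^{6L}\rho^{-2}\geq4\rho^{-2}$ on the support of $\psi_G$. If $G=\emptyset$ and there is no resonant pair, then $h_\cA=-\Delta\geq4\rho^{-2}$, because $\dim X_\cS\geq6$. If $G=\emptyset$ in case (ii), we apply Lemma~\ref{pair}. This proves (i) and (ii). In case (iii) we have shown that, on $\Omega\cap\{\rho\geq R\}$,
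\begin{equation}\label{omega}
h\geq cw,\qquad\text{and}\qquad h\geq3\rho^{-2}\ \text{ if no pair is resonant},
\end{equation}
with $c$ independent of $L$.

\smallskip\noindent\emph{Step 2: clusters of $k-1$ particles.} In case (iii), the corresponding functions $j_\cC$ have disjoint supports away from the origin. We split a general $\psi$ into the pieces $j_\cC\psi$ and $\psi_\Omega=\psi\prod_\cC\tilde\jmath_\cC$. By \eqref{omega}, the localization error of $\psi_\Omega$ is at most $\frac14h[\psi_\Omega]$ for large $L$.

On the support of $j_\cC\psi$ we have $h=h_\cC-\Delta_\xi+O(\rho^{-2-\beta})$, where $\xi=\xi_\cC$, and the error is at most $\frac14|q_\cC|^{-2}\one_{\{|q_\cC|\geq e^{-2L}|\xi|\}}$. By (i) or (ii), $\Lambda(h_\cC)\geq1$. Lemma~\ref{key}, applied for fixed $\xi$, shows that $\frac12h_\cC$ absorbs this error up to $o(|\xi|^{-2})$. Since $-\Delta_\xi\geq\frac14|\xi|^{-2}$, for large $R$ we conclude that
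\begin{equation}\label{star}
h[\psi]\geq\tfrac34h[\psi_\Omega]+\sum_{|\cC|=k-1}\Big(\tfrac12h_\cC[j_\cC\psi]+\tfrac18\|\rho^{-1}j_\cC\psi\|^2\Big).
\end{equation}
Together with \eqref{omega}, this proves (iii).
\end{proof}

\begin{note}\label{unif}
Suppose that there are no resonant pairs and that the potentials vanish outside a fixed ball. Then the above proof gives $h_\cS\geq c\rho^{-2}$ on $\{\rho\geq R\}$, with $c,R$ depending only on that ball, on the masses and on the subcriticality constants in the hypotheses. Indeed, the bound in the proof of Lemma~\ref{key} does not involve $\|\cV\|_\infty$.
\end{note}

\begin{proof}[Proof of Theorem~\ref{four}]
First we check that two resonant pairs cannot share a particle. This is the three-body Efimov effect, and we give the short argument for our class of potentials. Suppose that they do, and label the three particles as in Lemma~\ref{neg}. Take $\psi$ as in \eqref{trial} with $\cQ[\psi]<0$.

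Let $h^R$ be the Hamiltonian of the triple with potentials $R^2V_{ij}(R\,\cdot)$. It is non-negative by scaling. The zero-energy solutions of Lemma~\ref{dich} satisfy $f_\sigma^R:=Rf_\sigma(R\,\cdot)\to r_\sigma^{-1}$ in $L^2_{\rm loc}$. The rescaled potentials are $O(R^{-\beta})$ on the support of $\psi_0$. The same holds on the support of $b_\sigma$, except for the potential of the pair $\{0,\sigma\}$. By \eqref{gs},
\[
h^R\Big[\psi_0+\sum_\sigma f^R_\sigma b_\sigma\Big]=\|\nabla\psi_0\|^2+\sum_\sigma\Big(2\langle-\Delta\psi_0,f_\sigma^Rb_\sigma\rangle+\|f_\sigma^R\nabla b_\sigma\|^2\Big)+O(R^{-\beta}).
\]
This tends to $\cQ[\psi]<0$, which is a contradiction.

Proposition~\ref{ext}(iii) now gives $\Lambda(\cH)>0$, and the conclusion follows from Lemma~\ref{ball}(i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{res}]
We write $h=h_{n+1}$. By Proposition~\ref{ext}, $\Lambda(h_n)\geq4$ and $\Lambda(h)>0$. Lemma~\ref{ball}(ii) provides positive solutions $\varphi$ and $u$, which we symmetrize, such that
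\begin{equation}\label{apriori}
\jb{q}^{1-\eps}\varphi\in L^2,\qquad\jb{x}^{-1+\eps}u\in L^2,\qquad\text{for some }\eps\in(0,\tfrac12).
\end{equation}
We normalize $\varphi$. Proposition~\ref{ext}(i) also applies to the potential $tV$ with $t>1$ close to $1$, and it shows that $h_n\geq-c\Delta$ outside a ball. Using \eqref{gs} with $g=1-\zeta(|q|/r)$, we deduce that for large $r$
\begin{equation}\label{tail}
\int_{|q|>r}\big(\varphi^2+r^2|\nabla\varphi|^2\big)\leq Cr^{-2+2\eps}.
\end{equation}

\smallskip\noindent\emph{Step 1: an improved Hardy inequality.} By Lemma~\ref{ball}(i), $h_n\geq c\jb{q}^{-2}-C\one_B$ for some ball $B$. Let $\eta\in H^1(X_n)$ be supported in $\{|q|\leq r\}$, and choose $t\in\R$ such that $\int_B\varphi(\eta-t\varphi)=0$. By the Poincar\'e inequality on $B$,
\[
h_n[\eta-t\varphi]=h_n[\eta]=\int\varphi^2|\nabla(\eta/\varphi)|^2\geq c\int_B(\eta-t\varphi)^2 .
\]
Thus $h_n[\eta]\geq c\|\jb{q}^{-1}(\eta-t\varphi)\|^2$. Projecting $\eta$ on $\varphi$ in $L^2(\{|q|\leq r\})$, we get for large $r$
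\[
\|\eta\|^2\leq2\langle\varphi,\eta\rangle^2+Cr^2h_n[\eta].
\]
We apply this to $\eta=j_\cC\psi(\cdot,\xi)$ with $r=2e^{-L}|\xi|$, and insert the result in \eqref{star}, using \eqref{omega}. For $L$ large and $\psi$ supported in $\{\rho\geq R\}$, with $R$ large, we find
\begin{equation}\label{improved}
h[\psi]\geq2\|\rho^{-1}\psi\|^2-4\sum_{|\cC|=n}\big\||\xi|^{-1}F_\cC\psi\big\|^2,\qquad(F_\cC\psi)(\xi):=\int\varphi\,j_\cC\,\psi\;dq_\cC .
\end{equation}
We fix $\chi(t)=1-\zeta(t/2R)$. Increasing $R$, we may assume that $h=h_n-\Delta_\xi$ on the support of $\chi(\rho)j_\cC$, and that $h\geq c\rho^{-2}$ on $\{\rho\geq R\}$.

\smallskip\noindent\emph{Step 2: the amplitude of $u$.} By symmetry, $F:=\chi(|\xi|)F_\cC u$ does not depend on $\cC$. We have $\Delta F=f_0+\operatorname{div}f_1$ in $\R^3$, where $f_0,f_1\in L^2_{\rm loc}$ and, for large $|\xi|$,
\[
f_0=\int u\,\big(h_n(j_\cC\varphi)-\varphi\,\Delta_\xi j_\cC\big)\,dq,\qquad f_1=2\int u\,\varphi\,\nabla_\xi j_\cC\,dq .
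\]
The function $j_\cC$ is homogeneous of degree zero, and its derivatives are supported where $|q|$ is comparable with $|\xi|$. Hence \eqref{tail} gives
\[
|\xi|^2|f_0|+|\xi||f_1|\leq C|\xi|^{-1+\eps}\|u(\cdot,\xi)\|_{L^2(|q|\leq|\xi|)} .
\]
By \eqref{apriori}, $\jb{\xi}^2f_0$ and $\jb{\xi}f_1$ belong to $L^2(\R^3)$.

Choose $c_*\in\R$ such that $f_2=f_0-c_*\Delta(\chi(|\xi|)/|\xi|)$ has zero integral. The Fourier transforms satisfy $\hat f_1\in H^1$, $\hat f_2\in H^2$ and $\hat f_2(0)=0$. The Hardy inequality in $\R^3$ gives $|p|^{-1}\hat f_1,\ |p|^{-1}\nabla\hat f_2\in L^2$. The one-dimensional Hardy inequality along rays then gives $|p|^{-2}\hat f_2\in L^2$. Therefore $\Delta G=f_2+\operatorname{div}f_1$ has a solution $G\in L^2$. The function $F-c_*\chi/|\xi|-G$ is harmonic and belongs to $\jb{\xi}L^2(\R^3)$, so it vanishes. We have proved that
\begin{equation}\label{ampl}
F-c_*\chi(|\xi|)/|\xi|\in L^2(\R^3),
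\end{equation}
and $c_*\geq0$ because $F\geq0$.

\smallskip\noindent\emph{Step 3: the remainder.} For $p=0,1$ define
\[
v_p:=\chi(\rho)\sum_{|\cC|=n}j_\cC\,\varphi(q_\cC)\,|\xi_\cC|^{-p}.
\]
Since $|\xi|^{-p}$ is harmonic, for large $\rho$ every term of $hv_p$ contains a derivative of some $j_\cC$. By \eqref{tail}, its norm in $L^2(dq_\cC)$ is $O(|\xi|^{-p-3+\eps})$. Consequently
\begin{equation}\label{hv}
\rho^{1+p}\,hv_p\in L^2 .
\end{equation}
Let $v=\chi(\rho)u-c_*v_1$. Then $\rho^{-1}v$ and $\rho^2hv$ are in $L^2$. By \eqref{ampl} and \eqref{tail}, so is $F_\cC v$.

Take $g(\rho)=\min\{\rho,T^2/\rho\}$ and set $Y=\|\rho^{-1}gv\|$. By local elliptic estimates $gv\in H^1$. Since $|\nabla g|=g/\rho$, identity \eqref{gs} gives $h[gv]\leq Y^2+Y\|\rho^2hv\|$. On the support of $j_\cC$ one has $|g(\rho)-g(|\xi|)|\leq Ce^{-2L}g(\rho)$, hence
\[
|F_\cC(gv)|\leq|\xi|\,|F_\cC v|+Ce^{-2L}\|j_\cC gv(\cdot,\xi)\| .
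\]
If $L$ was chosen large enough, \eqref{improved} yields $h[gv]\geq\frac32Y^2-C$, with $C$ independent of $T$. So $Y$ stays bounded as $T\to\infty$, that is, $v\in L^2$.

\smallskip\noindent\emph{Step 4: $c_*>0$.} Suppose $c_*=0$, so that $u\in L^2$ and hence $u\in H^2$. Multiply the term $\cC$ of $v_0$ by $\zeta(|\xi_\cC|/T)$ and test the equation $hu=0$ with the resulting function. The commutator terms have norm $O(T^{-1/2})$, and therefore $\langle u,hv_0\rangle=0$.

For $t>0$ let $w_t=(tu-v_0)_+$, which belongs to $L^2$ since $0\leq w_t\leq tu$. We test $h(tu-v_0)=-hv_0$ with $\zeta(\rho/T)^2w_t$ and let $T\to\infty$. This shows that $w_t\in H^1$ and $h[w_t]=-\langle w_t,hv_0\rangle$. The function $\mu_t:=tu-w_t=\min\{tu,v_0\}$ is supported in $\{\rho\geq R\}$, and
\[
c\|\rho^{-1}\mu_t\|^2\leq h[\mu_t]=h[w_t]=\langle\mu_t,hv_0\rangle\leq\|\rho^{-1}\mu_t\|\,\|\rho\,hv_0\| .
\]
Since $u>0$, we have $\mu_t\uparrow v_0$ as $t\to\infty$. By \eqref{hv} it follows that $\rho^{-1}v_0\in L^2$. This is false, because $|\xi|^{-2}$ is not integrable at infinity in $\R^3$.

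Finally, we divide $u$ by $c_*$. By \eqref{tail}, $v_1$ differs from the sum in \eqref{sum} by an element of $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{five}(ii)]
We apply Lemma~\ref{neg} with $m_0=\frac n2$ and $m_1=m_2=\frac12$, so that $\vartheta=\vartheta_N$. Let $\cH^R$ be the Hamiltonian with potential $R^2V(R\,\cdot)$, which is unitarily equivalent to $R^2\cH$. With $D=\dim X_n$, set
\[
\varphi^R=R^{D/2}\varphi(R\,\cdot),\qquad u^R=R^{1+D/2}u(R\,\cdot).
\]
The probability densities $(\varphi^R)^2$ concentrate at the origin. The remainder in \eqref{sum} has norm $O(R^{-1/2})$ after this scaling, so
\begin{equation}\label{blow}
u^R-\sum_{|\cC|=n}\frac{\varphi^R(q_\cC)}{|\xi_\cC|}\longrightarrow0\qquad\text{in }L^2_{\rm loc}(X_{n+1}).
\end{equation}
Different terms of the sum concentrate on subspaces which meet only at the origin. They are thus asymptotically orthogonal on bounded sets.

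For $x\in X_N$ and a particle $j$, write $x=(Q_j,y_j)$, where $Q_j\in X_{n+1}$ is the configuration of the other particles. For a pair $\{i,j\}$, write $x=(q_{ij},z_{ij})$, where $q_{ij}\in X_n$ is the configuration of the other particles. Then $z_{ij}\in\R^6$ describes $i$, $j$ and the centre of mass of the rest. To a function \eqref{trial} we associate the symmetric function
\begin{gather*}
\Psi^R=\sum_{i<j}A_{ij}+\sum_jB_j,\\
A_{ij}=\varphi^R(q_{ij})\,\zeta(|q_{ij}|/\delta')\,\psi_0(z_{ij}),\qquad B_j=u^R(Q_j)\,\zeta(|Q_j|/\delta)\,a(y_j).
\end{gather*}
We take $\delta$ small, depending on $N$, and then $\delta'$ small, depending on the space given by Lemma~\ref{neg}. On the support of $B_j$, the particle $j$ is then well separated from a tight cluster formed by the others. On the support of $A_{ij}$, the particles $i$ and $j$ are separated from each other and from a tight cluster formed by the others. In particular, the $B_j$ have disjoint supports, so do the $A_{ij}$, and $A_{ij}$ overlaps only $B_i$ and $B_j$.

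For large $R$ the separated groups do not interact. By \eqref{tail},
\[
\cH^RA_{ij}=\varphi^R(q_{ij})\,\zeta(|q_{ij}|/\delta')\,(-\Delta\psi_0)(z_{ij})+o(1)\qquad\text{in }L^2 .
\]
By \eqref{gs}, $\cH^R[B_j]=\int(u^R)^2\,|\nabla(\zeta(|Q_j|/\delta)a(y_j))|^2$. Using \eqref{blow}, as $R\to\infty$ we get
\[
\cH^R[A_{ij}]\to\|\nabla\psi_0\|^2,\qquad\langle\cH^RA_{ij},B_j\rangle\to\Big\langle-\Delta\psi_0,\frac{b_1}{r_1}\Big\rangle,\qquad\cH^R[B_j]\to(N-1)\int\frac{|\nabla b_1|^2}{r_1^2}.
\]
Comparing with \eqref{Q}, we conclude that $\cH^R[\Psi^R]\to\binom N2\cQ[\psi]$, while $\|\Psi^R\|$ stays bounded.

We now undo the scaling. For every $R\geq R_0$ there is a $d$-dimensional space of symmetric functions, supported in $\{R<|x|<3e^\ell R\}$, on which $\cH\leq-cR^{-2}$. Here $R_0$ and $c$ depend on $\ell$. The values $R=R_0(3e^\ell)^m$, $m\in\mathbb N$, give disjoint supports, and the min-max principle yields
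\[
\liminf_{z\to0^-}\frac{\mathcal N(z)}{|\log|z||}\geq\frac{d}{2(\ell+\log3)} .
\]
We can take $d\geq s(\vartheta_N)\ell/\pi-1$, and the result follows as $\ell\to\infty$.
\end{proof}

\section{Construction of the Potential}\label{constr}

The potential will consist of a few wells surrounded by a high and wide barrier. Let $Z=-Z$ be a compact subset of $\R^3$, and let
\[
W_{\lambda,\mu}=W_0-\lambda W_1-\mu W_2,
\]
where $W_0,W_1,W_2\in C_c^\infty(\R^3)$ are even and $W_1,W_2\geq0$. Denote by $e_k(\lambda,\mu)$ the infimum of the form of $-\Delta+\sum_{i<j}W_{\lambda,\mu}(x_i-x_j)$ over normalized $H^1$ functions supported in
\[
Z_k:=\{x\in X_k\mid x_i-x_j\in Z\ \text{ for all }i\neq j\}.
\]
These energies are finite in our examples, and they are continuous and non-increasing in $\lambda$ and $\mu$.

\begin{lemma}\label{tune}
Suppose that there are $\lambda_-<\lambda_+$ and $\mu_-<\mu_+$ such that
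\begin{gather}
e_k(\lambda_+,\mu_+)>0\qquad\text{for }2\leq k<n,\label{c1}\\
e_n(\lambda_-,\mu_+)>0>e_n(\lambda_+,\mu_-),\label{c2}\\
e_{n+1}(\lambda_+,\mu_-)>0>e_{n+1}(\lambda_-,\mu_+).\label{c3}
\end{gather}
Then \eqref{A} holds for some even $V\in C_c^\infty(\R^3)$, which is radial if $Z,W_0,W_1,W_2$ are rotation invariant.
\end{lemma}

\begin{proof}
Take $b>2\max_{x\in Z}|x|$ such that the $W_i$ are supported in $\{|x|<b\}$. Let $U\geq0$ be smooth and even (radial in the invariant case), with $\{U>0\}=\{|x|<b\}\setminus Z$. We consider
\[
V=MU+W_{\lambda,\mu},\qquad M>0,\quad(\lambda,\mu)\in[\lambda_-,\lambda_+]\times[\mu_-,\mu_+].
\]
For every $M$, the inequality $h_k\geq0$ implies $e_k(\lambda,\mu)\geq0$. We first prove a partial converse.

\smallskip\noindent\emph{Claim. Consider a sequence of parameters with $M\to\infty$ and $(\lambda,\mu)$ converging to a point where $e_2,\dots,e_{k-1}\geq0$ and $e_k>0$. Assume that $h_k\geq c_0|x|^{-2}$ outside a ball, with $c_0>0$ and the ball fixed along the sequence. Then eventually $h_k\geq\eps\jb{x}^{-2}$ for some $\eps>0$.}

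\smallskip
Choose $\eps>0$ with $2\eps<\min\{c_0,\frac14,e_k\}$ and let $B$ be the ball of Lemma~\ref{ball}(i). If the claim fails, then along a subsequence there are normalized functions in $H^1_0(B)$ on which $h_k-2\eps\jb{x}^{-2}$ is negative. They are bounded in $H^1$. A weak limit point $\psi$ is normalized, vanishes where $\sum_{i<j} U(x_i-x_j)>0$, and satisfies
\begin{equation}\label{lim}
\int|\nabla\psi|^2+\sum_{i<j}W_{\lambda,\mu}(x_i-x_j)\,\psi^2\leq2\eps\|\jb{x}^{-1}\psi\|^2 .
\end{equation}
On the support of $\psi$, each difference $x_i-x_j$ lies in $Z$ or has length at least $b$. By the choice of $b$, the relation $|x_i-x_j|<b$ is transitive there, so it defines a partition of the particles. The sets corresponding to different partitions are at positive distance from each other, and $\psi$ splits accordingly.

For the partition with one block, the energy is at least $e_k$ times the squared norm. For any other partition the blocks do not interact and have non-negative internal energy, while the kinetic energy of their relative motion is at least $\frac14|x|^{-2}$. This contradicts \eqref{lim} and proves the claim.

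\smallskip
We now argue by induction on $k=2,\dots,n-1$ at the point $(\lambda_+,\mu_+)$. The bound outside a ball is the Hardy inequality for $k=2$, and it is given by Proposition~\ref{ext}(i) for $k\geq3$. It is uniform because $V$ increases with $M$. By \eqref{c1}, the claim and Lemma~\ref{dich}(i), $h_k$ is subcritical for large $M$. By monotonicity, there is $M_0$ such that $h_2,\dots,h_{n-1}$ are subcritical with uniform constants, for all $M\geq M_0$ and on the whole rectangle.

In the same way, \eqref{c2} shows that $h_n\geq0$ for $\lambda=\lambda_-$, after increasing $M_0$, and that $h_n\not\geq0$ for $\lambda=\lambda_+$. The set of $(\lambda,\mu)$ with $h_n\geq0$ is closed and convex. Therefore
\[
\lambda_M(\mu):=\max\{\lambda\in[\lambda_-,\lambda_+]\mid h_n\geq0\}<\lambda_+
\]
is concave and upper semicontinuous, hence continuous on $[\mu_-,\mu_+]$. Along its graph, Proposition~\ref{ext}(iii) and Remark~\ref{unif} give a Hardy bound for $h_{n+1}$ outside a ball, uniformly in $\mu$ and $M$.

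By \eqref{c3}, $h_{n+1}\not\geq0$ at $(\lambda_M(\mu_+),\mu_+)$. On the other hand, at any limit point of $(\lambda_M(\mu_-),\mu_-)$ as $M\to\infty$, we have $e_2,\dots,e_n\geq0$ and $e_{n+1}>0$. By the claim we can fix $M\geq M_0$ such that $h_{n+1}\geq0$ at $(\lambda_M(\mu_-),\mu_-)$. Let $\mu_0<\mu_+$ be the largest $\mu$ such that $h_{n+1}\geq0$ at $(\lambda_M(\mu),\mu)$, and let $V$ be the corresponding potential.

It remains to check criticality. Suppose that $h_k\geq c\jb{x}^{-2}$ for this potential, with $k=n$ or $k=n+1$. By Lemma~\ref{ball}(i), $h_k$ remains non-negative under small changes of the parameters, as long as the Hardy bound outside a ball holds uniformly. For $k=n$ we could then increase $\lambda$, and for $k=n+1$ we could increase $\mu$ along the graph. Both contradict maximality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{five}(i)]
\emph{The general case.} Let $a_i=(10^{i+1},0,0)$ for $i=0,\dots,n$, and let $Z$ be the union of the closed unit balls centred at the points $a_i-a_j$, $i\neq j$. We choose $W_0,W_1,W_2$ so that, on the ball centred at $a_i-a_j$,
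\[
W_{\lambda,\mu}(x)=\omega^2|x-a_i+a_j|^2-\lambda_{ij},\qquad\lambda_{ij}=\begin{cases}\mu&\text{if }0\in\{i,j\},\\ \lambda&\text{otherwise.}\end{cases}
\]

Let $x\in Z_k$, and for $p\geq2$ let $d_p$ be the centre of the ball containing $x_p-x_1$. For $p\neq q$, the vector $d_p-d_q$ is within distance $3$ of some centre. A non-trivial integer combination of the $a_i$ with coefficients of modulus at most $3$ has length at least $10$. Hence $d_p$ and $d_q$, written in the form $a_i-a_j$, are distinct and share either the first or the second index. It follows that all the $d_p$ share the first index, or all share the second.

Thus there are distinct indices $i_1,\dots,i_k$ and a common sign such that $x_p-x_q$ lies in the ball centred at $\pm(a_{i_p}-a_{i_q})$. In other words, $Z_k$ is a disjoint union of translates of $\{x\in X_k:|x_p-x_q|\leq1\ \forall p,q\}$, and
\[
e_k(\lambda,\mu)=\min_{I\subseteq\{0,\dots,n\},\ |I|=k}\ \sum_{i<j,\ i,j\in I}(\ell_k-\lambda_{ij}).
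\]
Here $\binom k2\ell_k$ is the lowest Dirichlet eigenvalue, on the latter set, of
\[
-\Delta+\omega^2\sum_{p<q}|x_p-x_q|^2=-\Delta+k\omega^2|x|^2 .
\]
As $\omega\to\infty$ it is asymptotic to the oscillator energy $3(k-1)\sqrt k\,\omega$, so that $\ell_k/\omega\to6/\sqrt k$. We fix $\omega$ such that $\ell_2>\ell_3>\dots>\ell_{n+1}$.

The function $e_{n+1}(\ell_n,\mu)$ is affine and strictly decreasing in $\mu$, and it is negative at $\mu=\ell_n$. Let $\mu_*$ be its zero. We choose $\mu_-<\mu_*<\mu_+<\ell_n$, and then $\lambda_\pm=\ell_n\pm\eps$ with $\eps$ small. Conditions \eqref{c1}--\eqref{c3} are satisfied, the negative value in \eqref{c2} being given by $I=\{1,\dots,n\}$.

\smallskip\noindent\emph{A radial potential for $n=3$.} Let $Z$ be the union of the shells $\big||x|-d\big|\leq\eta$ for $d=1,2,3$, with $\eta$ small. We set $W_{\lambda,\mu}=\omega^2(|x|-d)^2-\lambda$ on the first two shells, and $W_{\lambda,\mu}=\omega^2(|x|-3)^2-\mu$ on the third. The set $Z_k$ splits according to the shells $d_{pq}$ containing the differences. On each part we consider
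\[
T_k=-\Delta+\omega^2\sum_{p<q}\big(|x_p-x_q|-d_{pq}\big)^2 .
\]
We need three estimates.

First, $T_k\geq(k-1)\sqrt k\,\omega$. Indeed, as in \cite{HP}, we write $-\Delta=\frac2k\sum_\tau(-\Delta_{q_\tau})$, where $\tau$ runs over the pairs. After the radial reduction, the contribution of each pair is bounded below by the oscillator $-\frac4k\partial_r^2+\omega^2(r-d)^2\geq2\omega/\sqrt k$.

Second, for $k=3,4$ this bound is attained up to $o(\omega)$ near $k$ collinear points with unit spacing. As a trial function we take the oscillator ground state in the longitudinal displacements, with a fixed cutoff, times a bump of width $\omega^{-1/3}$ in the transversal ones. The transversal kinetic energy is $O(\omega^{2/3})$, and the distances differ from their longitudinal values by $O(\omega^{-2/3})=o(\omega^{-1/2})$.

Third, if all $d_{pq}\in\{1,2\}$ and $\eta$ is small, then $T_4\geq7.3\,\omega$ for every $\omega>0$. By compactness, we only have to consider the case in which some configuration has exactly the distances $d_{pq}$. All the $d_{pq}^2$ are congruent to $1$ modulo $3$. Hence the matrix with entries $2(x_p-x_4)\cdot(x_q-x_4)$, $p,q\leq3$, has determinant congruent to $4$, and the configuration is a non-degenerate tetrahedron. Its faces are equilateral or have sides $2,2,1$. The squared cosines of the angles of a face add up to $\frac34$ or $\frac{57}{64}$, respectively.

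Let $K$ be the Gram matrix of the gradients of the six distances, which is positive definite. Its entries are $2$ on the diagonal, the cosine of the angle for adjacent edges, and $0$ for opposite edges. Thus $\operatorname{tr}K=12$ and $\operatorname{tr}K^2<32$. By H\"older's inequality,
\[
\operatorname{tr}\sqrt K\geq\frac{(\operatorname{tr}K)^{3/2}}{(\operatorname{tr}K^2)^{1/2}}>\sqrt{54}>7.34 .
\]
Replacing a function by its quadratic mean over $O(3)$ does not increase its energy, so we may restrict to functions of the six distances. In these variables the kinetic matrix and the volume density are constant up to factors which tend to $1$ as $\eta\to0$. The resulting oscillator has ground state energy $\omega\operatorname{tr}\sqrt K$, and the third estimate follows.

We fix such an $\eta$ and set $\lambda_-=\mu_+=1.1\,\omega$, $\lambda_+=1.2\,\omega$, $\mu_-=-\omega$. For large $\omega$ we obtain
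\begin{gather*}
e_2(\lambda_+,\mu_+)\geq(\sqrt2-1.2)\,\omega>0,\\
e_3(\lambda_-,\mu_+)\geq(2\sqrt3-3.3)\,\omega>0,\qquad e_3(\lambda_+,\mu_-)\leq(2\sqrt3-3.6+o(1))\,\omega<0,\\
e_4(\lambda_+,\mu_-)\geq\min\{7.3-7.2,\ 6-5\}\,\omega>0,\qquad e_4(\lambda_-,\mu_+)\leq(6-6.6+o(1))\,\omega<0 .
\end{gather*}
The second entry of the minimum accounts for the parts of $Z_4$ with some $d_{pq}=3$. There $T_4\geq6\omega$, while the depths of the wells add up to at most $5\lambda_++\mu_-=5\omega$. Lemma~\ref{tune} concludes the proof.
\end{proof}

\appendix
\section{Properties of the Zero-Energy Solutions}\label{app}

The following arguments are standard (compare \cite{Ag}, \cite{PT}, \cite{BBV}).

\begin{lemma}\label{ball}
Let $h=-\Delta+\cV$ with $\cV$ bounded, and assume that $h\geq c_0|x|^{-2}$ on $\{|x|\geq R_0\}$, where $c_0>0$.
\begin{enumerate}
\item[(i)] For $0<\eps\leq c_0/2$ there are a ball $B$ and a function $\chi\in C_c^\infty(B)$, depending only on $R_0$ and $\eps$, such that
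\[
\big(h-\eps\jb{x}^{-2}\big)[\psi]\geq\big(h-2\eps\jb{x}^{-2}\big)[\chi\psi],\qquad\psi\in H^1 .
\]
In particular, $h\geq\eps\jb{x}^{-2}-C\one_B$, and the negative spectral subspace of $h$ is finite-dimensional.
\item[(ii)] If $h$ is critical, there is $u>0$ with $hu=0$ and $\jb{x}^{s-1}u\in L^2$ for all $0\leq s<\sqrt{\Lambda(h)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose a partition $\chi^2+\tilde\chi^2=1$, with $\chi=1$ on $\{|x|\leq R_0\}$, varying so slowly in $\log|x|$ that the localization error is at most $\eps\jb{x}^{-2}$. The inequality follows from the IMS formula. Its right-hand side is non-negative as soon as $\chi\psi$ is orthogonal to finitely many Dirichlet eigenfunctions on $B$.

(ii) There are $\psi_j\geq0$ with $\|\jb{x}^{-1}\psi_j\|=1$ and $h[\psi_j]\to0$. By the IMS formula and $h\geq0$, they are bounded in $H^1_{\rm loc}$. By (i), a limit point $u\geq0$ does not vanish identically. It solves $hu=0$, by the Cauchy--Schwarz inequality for the form of $h$, and it is positive by Harnack's inequality. Moreover, $\jb{x}^{-1}u\in L^2$.

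Let $s^2<t<\Lambda(h)$ and $g=(1-\zeta(|x|/R))\min\{|x|,T\}^s$, with $R$ large and fixed. We apply \eqref{gs}, with a further cutoff at infinity which can be removed because $\jb{x}^{-1}u\in L^2$. The result is $(t-s^2)\||x|^{-1}gu\|^2\leq C$, uniformly in $T$.
\end{proof}

\begin{lemma}\label{dich}
Assume \eqref{decay}.
\begin{enumerate}
\item[(i)] If $h_\cC\geq\eps\jb{q}^{-2}$ for some $\eps>0$, and $\cC$ is a pair or has only subcritical proper subclusters, then $\cC$ is subcritical.
\item[(ii)] For a resonant pair $\sigma$ there is $f>0$ with $h_\sigma f=0$ and $|q|f(q)\to1$ as $|q|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $h_\cC=-\Delta+\cV$. For $t>1$ close to $1$ we have $\Lambda(-\Delta+t\cV)>0$. For a pair this follows from \eqref{decay} and the Hardy inequality. Otherwise it follows from Proposition~\ref{ext}(i), whose proof does not use the present lemma. By Lemma~\ref{ball}(i), $-\Delta+t\cV\geq-C\one_B$. A suitable convex combination with $h_\cC$ gives $-\Delta+t'\cV\geq0$ for some $t'>1$, that is, $h_\cC\geq-(1-1/t')\Delta$.

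(ii) We may assume $\beta<1$, and we write $r=|q|$. Lemma~\ref{ball}(ii) gives $f>0$ with $\jb{q}^{-1}f\in L^2$. Harnack's inequality on dyadic annuli then yields $f=o(r^{-1/2})$. Outside a ball $r^{-1/2}$ is a positive supersolution, so the comparison principle holds there for functions which are $o(r^{-1/2})$. For large $r$, the function $r^{-1}-r^{-1-\beta/2}$ is a supersolution and $r^{-1}+r^{-1-\beta/2}$ is a subsolution. Hence $c\leq rf\leq C$ for large $r$. Finally, $f=-(4\pi r)^{-1}*(\cV f)$ with $\cV f=O(r^{-3-\beta})$, so $rf$ has a limit, which we normalize to $1$.
\end{proof}

\end{document}
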